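\documentclass[12pt,leqno]{article}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{hypotheses}[theorem]{\bf Hypotheses}

\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\pf}{\noindent{\bf Proof.} \ }
\newcommand{\qed}{\hfill$\blacksquare$\par\vspace*{0.8em}}

\begin{document}

\Large \noindent
{\bf The speed of fronts for a nonlocal monostable equation
with genetic drift}

\normalsize
\vspace*{1.6em}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent {\bf Abstract} \
We study the nonlocal Fisher-KPP equation on $\Z^d$ with the sampling noise
of a population of size $N$ per site,
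\[du=(\mu*u-u+f(u))\,dt+\sqrt{u(1-u)/N}\,dB,\]
where $\mu$ has exponential tails and $ru(1-u)\leq f(u)\leq ru$.
Let $c_*$ be the minimal speed of traveling waves of the equation without noise.
We prove that, for every $d\geq1$, a planar front advances with speed
\[c_*-\frac{K}{\bigl(\log N+\frac{3(d+1)}2\log\log N\bigr)^2}
+O\Bigl(\frac1{(\log N)^3}\Bigr),\]
where $K$ is an explicit positive constant.
For $d=1$, this is the expansion conjectured by Brunet, Derrida, Mueller
and Munier, with its term $3\log\log N$.
For $d\geq2$, it shows how that term depends on the dimension.

\vspace*{0.4em}

\noindent Keywords: spreading speed, convolution model, stepping stone model,
stochastic Fisher-KPP equation, Brunet-Derrida correction,
branching random walk.

\vspace*{0.8em}

\noindent AMS Subject Classification: 35K57, 45J05, 60H10, 60J80, 60K35.

\newpage

\section{Introduction}

Fisher [9] and Kolmogorov, Petrovsky and Piskunov [16] described the advance
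of a favorable gene by a traveling wave. When offspring settle at a random
distance from their parents, the frequency $u$ of the gene obeys
\[u_t=\mu*u-u+f(u).\tag{1.1}\]
Here $\mu$ is a probability measure, $(\mu*u)(x)=\int u(x-y)\,d\mu(y)$,
and $f$ is Lipschitz continuous with $f(0)=f(1)=0$ and $f>0$ in $(0,1)$.
After Schumacher [20] and Coville, D\'avila and Mart\'inez [8],
Yagisita treated arbitrary measures on $\R$, including discrete ones.
With fronts moving to the right, his result reads as follows.

\vspace*{0.4em}

\noindent{\bf Theorem} ([24]) \
{\it If $\int e^{\lambda y}d\mu(y)<+\infty$ for some $\lambda>0$, then the
speeds of monotone traveling waves of (1.1) form a half line $[c_*,+\infty)$.
If this integral diverges for every $\lambda>0$, $f\in C^1$ and $f'(0)>0$,
then there is no traveling wave.}

\vspace*{0.4em}

\noindent
For later work on (1.1), see [1, 4, 10] on heavy tails and acceleration,
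and [11] on the logarithmic delay of the front.

The number $c_*$ is meant to be the speed of an actual population.
However, when $f(u)\leq f'(0)u$, it is determined by the region where $u$
is very small, and there a finite population is far from (1.1).
For heavy tails even the order of growth changes [12].
This paper determines what becomes of $c_*$ when the tails are exponential.
We place a population of size $N$ at each site of $\Z^d$ and consider
\[du_t(x)=\bigl(\mu*u_t-u_t+f(u_t)\bigr)(x)\,dt
+\sqrt{\frac{u_t(x)(1-u_t(x))}{N}}\;dB_t(x),\tag{1.2}\]
where the $B(x)$, $x\in\Z^d$, are independent Brownian motions.
This is the stepping stone model [15] with selection.
It has a unique strong solution with values in $[0,1]^{\Z^d}$, see [21].

Brunet and Derrida [5] predicted that noise of this kind reduces the speed
by $K/(\log N)^2$. After a partial result of Conlon and Doering [7],
Mueller, Mytnik and Quastel confirmed the prediction for local diffusion
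on the line:

\vspace*{0.4em}

\noindent{\bf Theorem} ([19]) \
{\it Fronts of $u_t=u_{xx}+u(1-u)+\sqrt{u(1-u)/N}\,\dot W$, where $\dot W$
is space-time white noise, have the speed}
\[2-\frac{\pi^2}{(\log N)^2}+O\Bigl(\frac{\log\log N}{(\log N)^3}\Bigr).\]

\noindent
B\'erard and Gou\'er\'e [2] obtained the same leading correction for a
branching random walk with selection of the $N$ rightmost particles.
In 2006, Brunet, Derrida, Mueller and Munier [6] conjectured the next term:
in one dimension, $\log N$ should be replaced by $\log N+3\log\log N$.
This length appears rigorously for branching Brownian motion with absorption
in Berestycki, Berestycki and Schweinsberg [3], and with selection in
Maillard [18]. Both papers describe the process on the time scale $(\log N)^3$.
As far as we know, the conjecture has not been proved for the asymptotic speed
of any stochastic Fisher-KPP equation. For $d\geq2$, we know of no proof
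even of the leading correction.

We prove the conjecture for (1.2) and find its form in every dimension.
Let $r>0$, let $\mu$ be a probability measure on $\Z^d$, and put
\[\Lambda(\xi):=\sum_y\mu(y)e^{\xi\cdot y}-1+r\qquad(\xi\in\R^d).\]
Let $e_1,\dots,e_d$ be the coordinate vectors.
The following is assumed throughout.

\vspace*{0.4em}

\noindent{\bf (H)} \ {\it $\mu(e_k)>0$ for $k=1,\dots,d$.
There is $\lambda>0$ such that $\Lambda$ is finite near $0$ and near
$p:=\lambda e_1$, and $\lambda\,\partial_1\Lambda(p)=\Lambda(p)$.}

\vspace*{0.4em}

\noindent
The second requirement follows from the first if $\Lambda$ is finite
everywhere, for example if $\mu$ has bounded support or Gaussian tails.
No symmetry is needed. Put
\[c_*:=\frac{\Lambda(p)}\lambda=\min_{l>0}\frac{\Lambda(le_1)}l,\qquad
\sigma^2:=\sum_y y_1^2e^{\lambda y_1}\mu(y).\]
If $f(u)\leq f'(0)u$ and $r=f'(0)$, then $c_*$ is the minimal speed of planar
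waves of (1.1) in the direction $e_1$; see [20, 23]. Further, put
\[\gamma:=\frac{3(d+1)}2,\qquad L_N:=\log N+\gamma\log\log N,\qquad
\hat c_N:=c_*-\frac{\pi^2\lambda\sigma^2}{2L_N^2}.\]
Let $u$ solve (1.2) with $u_0=\one_{\{x_1\leq0\}}$.
Its upper and lower speeds are
\[c_N^+:=\inf\Bigl\{c\ \Big|\ \lim_{t\to\infty}\sup_{x_1\geq ct}\E u_t(x)=0\Bigr\},\]
\[c_N^-:=\sup\Bigl\{c\ \Big|\ \lim_{t\to\infty}\inf_{x_1\leq ct}\E u_t(x)=1\Bigr\}.\]
Clearly $c_N^-\leq c_N^+$. Our main results are two matching estimates.

\begin{theorem} \
Suppose $f(u)\leq ru$ on $[0,1]$. Then there is a constant $C$ such that
$c_N^+\leq\hat c_N+C(\log N)^{-3}$ for all large $N$.
\end{theorem}

\begin{theorem} \
Suppose $f(u)\geq ru(1-u)$ on $[0,1]$. Then there is a constant $C$ such that
$c_N^-\geq\hat c_N-C(\log N)^{-3}$ for all large $N$.
\end{theorem}

\begin{corollary} \
Suppose $ru(1-u)\leq f(u)\leq ru$, and put $K:=\pi^2\lambda\sigma^2/2$.
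Then, as $N\to\infty$,
\[c_N^\pm=c_*-\frac K{(\log N)^2}+3(d+1)K\,\frac{\log\log N}{(\log N)^3}
+O\Bigl(\frac1{(\log N)^3}\Bigr).\]
\end{corollary}

\noindent
For $d=1$, this is the formula of [6]. It covers, for instance, the discrete
equation with $\mu=(\delta_1+\delta_{-1})/2$ and $f(u)=ru(1-u)$.
The coefficient for $d\geq2$ seems to be new even as a prediction.
If $\mu$ has full support, a change of lattice basis gives the corresponding
result in any rational direction. We do not treat the white noise equation
of [19], nor the fluctuations of the front.

The value of $\gamma$ has a simple origin. A front whose leading edge has
length $L$ loses $K/L^2$ in speed, and it renews itself in a time $L^3$.
During this time a lineage explores a transversal volume $L^{3(d-1)/2}$.
In the proof of Theorem 1, the individuals at the rear of this region
contribute at most a multiple of $Ne^{-L}L^{3(d-1)/2}$ to the speed.
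The sum of the two terms is smallest at $L=L_N+O(1)$.

For Theorem 1, we construct a Lyapunov functional by integrating a Laplace
functional over all translates of one barrier. It plays the part of a sum of
local fractional moments, a device known from directed polymers [17].
For Theorem 2, we use the duality of Shiga and Uchiyama [22] and restart the
dual process from a single particle once in a time of order $L^3$.
The sine-shaped barriers come from [5], and the moment estimates in a strip
follow ideas of Kesten [14] and of [3].

Section 2 contains the barriers. Theorem 1 is proved in Section 3.
Section 4 collects estimates for a random walk in a strip, and Section 5
applies them to a branching random walk with competition.
Theorem 2 is proved in Section 6.
The letter $C$ denotes large constants, which may change from line to line
and do not depend on $N$, $L$ or $t$. Constants $C_N$ may depend on $N$.

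\section{Barriers for nonlocal operators on an interval}

Put $\sigma_0:=\lambda\sigma$. Fix $\delta\in(0,1/(12d)]$ so small that
$\Lambda$ is finite near $(1\pm5\delta)p$.
The parameter $L$ is always large, and
\[\theta:=\pi/L,\qquad\omega:=\sigma_0^2\theta^2/2,\qquad
D(z):=\max\{\min\{z,L-z\},0\},\]
\[\rho_-(z):=e^{-\delta z},\qquad\rho_+(z):=e^{-\delta(L-z)},\qquad
\rho:=\rho_-+\rho_+.\]
We work with the following class of operators on $\R$.

\begin{hypotheses} \
Let $C_0$ be a fixed constant. The operator
\[\A\phi(z):=\int_{\R}\bigl(\phi(z+y)-\phi(z)\bigr)\,d\nu(y)-c\,\phi'(z)\]
is given by a Borel measure $\nu$ and a number $c$ such that

{\rm (i)} \ $\int e^{5\delta|y|}d\nu(y)+|c|\leq C_0$,

{\rm (ii)} \ $|\int y\,d\nu(y)-c|\leq C_0\theta^2$,

{\rm (iii)} \ $|\int y^2d\nu(y)-\sigma_0^2|\leq C_0\theta$.
\end{hypotheses}

\noindent
The constants and functions in this section are the same for all such operators.

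\begin{lemma} \
There are constants $b,\kappa>0$ and Lipschitz functions
$W,\tilde W:\R\to[2,+\infty)$ such that, with $I:=(b,L-b)$, the following hold.

{\rm (i)} \ $|W'|\leq2$, $C^{-1}(1+D)\leq W\leq2+D$ and $\tilde W\leq2+D$.

{\rm (ii)} \ $(\A+\omega)W\leq-\kappa\rho$ and
$\A\tilde W\leq-\sigma_0^2/(2L)$ on $I$.
\end{lemma}

\pf
Let $\vartheta\in[\theta,2\theta]$, and let $S$ be a translate of
$\vartheta^{-1}\sin\vartheta z$. We have $|S'|\leq1$, $S''=-\vartheta^2S$
and $|S'''|\leq\vartheta^2$. So Taylor's formula gives
\[|(\A+\sigma_0^2\vartheta^2/2)S|\leq C_1\theta^2\tag{2.1}\]
with a constant $C_1$. Put $B:=1+4C_1/\sigma_0^2$, so that
$B\omega\geq2C_1\theta^2$. Next, $e^t-1-t\geq t^2e^{-|t|}/2$, and
\[\int y^2e^{-\delta|y|}d\nu\geq
\Bigl(\int y^2d\nu\Bigr)^2\Big/\int y^2e^{\delta|y|}d\nu\geq C^{-1}.\]
Together with Hypothesis 4 (ii), this yields
$\A\rho_\pm\geq2\kappa\rho_\pm$ for some $\kappa>0$. Hence the functions
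\[w:=\theta^{-1}\sin\theta z-B-\rho,\qquad\tilde w:=z(L-z)/L-\rho\]
satisfy $(\A+\omega)w\leq-2\kappa\rho$ and
$\A\tilde w\leq-\sigma_0^2/(2L)-2\kappa\rho$ on $(0,L)$.

Put $W:=\max\{w,2\}$ and $\tilde W:=\max\{\tilde w,2\}$.
Both $w$ and $\tilde w$ are negative outside $(0,L)$, and on $(0,L)$ they lie
between $D/2-B-2$ and $D$. This gives (i).
It also shows that $W=w$ and $\tilde W=\tilde w$ on $[b_0,L-b_0]$,
where $b_0:=2(B+4)$. Therefore
\[0\leq W-w\leq C(\rho_-^2+\rho_+^2)\quad\text{on }\R,\]
and the same holds for $\tilde W-\tilde w$. For $b>b_0$ and $z\in I$, we get
\[\A W(z)-\A w(z)=\int(W-w)(z+y)\,d\nu(y)\leq Ce^{-\delta b}\rho(z),\]
and likewise for $\tilde W$. We choose $b$ with $Ce^{-\delta b}\leq\kappa$.
\qed

\begin{lemma} \
There are a constant $b_2>b$ and Lipschitz functions
$0\leq U\leq\varphi\leq L$ vanishing outside $I$, with $U(L-b_2)\geq1$,
such that
\[(\A+\omega+C\theta^3)U\geq0,\qquad\A\varphi\geq-C\theta^2-CL\rho_+\]
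on $I$. If $c\neq0$, finitely many corner points are excepted.
\end{lemma}

\pf
Put $b_2:=b+2B$, $\vartheta:=\pi/(L-2b_2)$ and
$\omega_1:=\sigma_0^2\vartheta^2/2$. Then
$\omega\leq\omega_1\leq\omega+C\theta^3$. The function
$w_1:=\vartheta^{-1}\sin\vartheta(z-b_2)+B$ is negative on
$[-L/2,3L/2]\setminus I$. Let $U:=\max\{w_1,0\}\one_I$.
It is $1$-Lipschitz, and $U(L-b_2)=B$.
We have $U\geq w_1$ on $[-L/2,3L/2]$ and $U\geq w_1-L$ on $\R$.
Where $U>0$, (2.1) gives
\[(\A+\omega_1)U\geq B\omega_1-C_1\theta^2-L\,\nu(\{|y|>L/2\})\geq0.\]
Where $U=0$, the inequality $\A U\geq0$ is clear.

Put $\varphi(z):=\max\{\min\{z-b,\,L(L-b-z)\},0\}$. Then $U\leq\varphi$.
We have $\varphi(z)=z-b$ on $[b,L-b-1]$ and
$\varphi(z)\geq z-b-CL\rho_+(z)$ on $\R$.
So the estimate for $\A\varphi$ on $(b,L-b-1)$ follows from
Hypotheses 4 (i) and (ii). On the rest of $I$, it follows from
$\A\varphi\geq-CL$.
\qed

\section{Proof of Theorem 1}

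In this section $L:=L_N$. Put $v:=\nabla\Lambda(p)$,
$\Sigma:=\nabla^2\Lambda(p)$ and $n:=\Sigma p/\sigma_0^2$.
Then $p\cdot v=\Lambda(p)=\lambda c_*$ and $p\cdot n=1$.
Let $\Pi$ be the orthogonal projection onto $n^\perp$, and put
\[\ell(w):=\theta^{3/2}|\Pi w|,\qquad\zeta(w):=p\cdot w-\ell(w),\qquad
v_\theta:=v-\omega n.\]
For $d=1$, we have $\ell=0$. In general,
\[\zeta(w)=\min\{(p+p')\cdot w\ |\ p'\cdot n=0,\ |p'|\leq\theta^{3/2}\},
\tag{3.1}\]
so $\zeta(w+w')\geq\zeta(w)+\zeta(w')$.
In the coordinates $(\zeta,\Pi w)$, the Lebesgue measure is a constant
multiple of $d\zeta\,d(\Pi w)$.

With a constant $A\geq1$ to be chosen, define
\[H(z):=Ae^{\min\{z,L\}-L}\,W(z),\qquad h(w):=H(\zeta(w)).\]
Since $|W'|\leq W$, and $W=2$ on $[L,+\infty)$, the function $H$ is
nondecreasing, with $H\leq2A$ and $H'\leq2H$. Put
\[\mathcal Kh(w):=\sum_y\mu(y)h(w+y)+(r-1)h(w),\qquad
R:=\mathcal Kh-v_\theta\cdot\nabla h-h^2/2.\]

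\begin{lemma} \
There are constants $A$ and $C_2$ such that
$R\leq C\theta^3h+e^{-L}R_0$ almost everywhere, where
\[R_0:=C_2\,e^\zeta\,\one_{\{\zeta\leq b\}}
-\kappa\,e^{(1-\delta)\zeta}\,\one_{\{\zeta\in I\}}.\]
\end{lemma}

\pf
Fix $w$, put $z:=\zeta(w)$, and let $\tilde p=p+p'$ attain the minimum
in (3.1). Then $\zeta(w+y)\leq z+\tilde p\cdot y$, and
$\nabla\zeta(w)=\tilde p$ for almost every $w$.
Let $\nu$ be the image of the measure $e^{\tilde p\cdot y}\mu(y)$ under
$y\mapsto\tilde p\cdot y$, and put
$c:=\tilde p\cdot v_\theta=\tilde p\cdot v-\omega$.
Because $p\cdot\Sigma p'=0$ and $|p'|^2\leq\theta^3$, Taylor's formula gives
\[\Lambda(\tilde p)-c=\omega+O(\theta^3),\qquad
\int y\,d\nu-c=\tilde p\cdot(\nabla\Lambda(\tilde p)-v)+\omega=O(\theta^2),\]
\[\int y^2d\nu=\tilde p\cdot\nabla^2\Lambda(\tilde p)\,\tilde p
=\sigma_0^2+O(\theta^{3/2}).\]
So the corresponding operator $\A$ satisfies Hypotheses 4, with $C_0$
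depending only on $\mu$ and $r$.

Now $H$ is nondecreasing, and $H(z')\leq Ae^{z'-L}W(z')$ with equality for
$z'\leq L$. Hence, if $z<L$,
\[R(w)\leq Ae^{z-L}\bigl(\A W(z)+(\Lambda(\tilde p)-c)W(z)\bigr).\]
For $z\in I$, Lemma 5 bounds this by
$C\theta^3h(w)-\kappa e^{-L}e^{(1-\delta)z}$.
For $z\leq b$, it is at most $CAe^{z-L}$.
For $z\geq L-b$, we have $h(w)\geq2Ae^{-b}$, so
$R(w)\leq CA-2A^2e^{-2b}$ with $C$ independent of $A$.
This is negative when $A$ is large.
\qed

For $u\in[0,1]^{\Z^d}$ and $a\in\R^d$, put
\[\Psi(a):=N\sum_xh(x-a)u(x),\qquad\Phi(a):=e^{-\Psi(a)},\qquad
\chi(a):=e^{p\cdot a/2-\theta^3|\Pi a|}.\]
Our Lyapunov functional is
\[F(u):=\int_{\R^d}\chi(a)(1-\Phi(a))\,da.\]
The next lemma controls the rear of the front.
It uses nothing about $u$ except $0\leq u\leq1$.

\begin{lemma} \
If $F(u)<+\infty$, then
\[Ne^{-L}\int_{\R^d}\chi(a)\Phi(a)\sum_xu(x)R_0(x-a)\,da\leq C\theta^3F(u).\]
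\end{lemma}

\pf
We have $e^{-L}|R_0|\leq Ch$ and $\Phi\Psi\leq1-\Phi$, so the expression
converges absolutely. It equals $Ne^{-L}\sum_xu(x)Z(x)$, where
\[Z(x):=\int_{\R^d}\chi(x-w)\Phi(x-w)R_0(w)\,dw.\]
Put $\Omega:=\theta^{-3(d-1)/2}$ and
$\mathcal B_k:=\{w\ |\ k\leq\zeta(w)\leq k+1,\ \ell(w)\leq1\}$.
The volume of $\mathcal B_k$ is a constant multiple of $\Omega$, and any
translate of $\mathcal B_k$ contains at most $C\Omega$ lattice points.
From $p\cdot w=\zeta(w)+\ell(w)$, we have
\[e^{-\zeta(w)/2-\ell(w)}\leq\frac{\chi(x-w)}{\chi(x)}
\leq e^{-\zeta(w)/2-\ell(w)/4}.\]
So the positive part of $R_0$ contributes at most $C\Omega\chi(x)$ to $Z(x)$.
Let $k>b$ be a constant. We keep the negative part only on $\mathcal B_k$.
Since $\delta\leq1/4$, we obtain
\[Z(x)\leq\Omega\chi(x)\Bigl(C-C^{-1}e^{k/4}
\inf_{w\in\mathcal B_k}\Phi(x-w)\Bigr)\]
with $C$ independent of $k$.
Fix $k$ so large that $Z(x)\leq0$ whenever $\Psi(x-w)\leq1$ for all
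$w\in\mathcal B_k$.

Suppose $Z(x)>0$. Then $\Psi(x-w_0)>1$ for some $w_0\in\mathcal B_k$.
For $w\in\mathcal B_{k+3}$, we have
$\zeta(w-w_0)\geq\zeta(w)-\zeta(w_0)-2\ell(w_0)\geq0$.
As $\zeta$ is superadditive and $H$ is nondecreasing, this implies
$\Psi(x-w)\geq\Psi(x-w_0)>1$. Therefore, for every $x$,
\[Z(x)\leq C\int_{\mathcal B_{k+3}}\chi(x-w)(1-\Phi(x-w))\,dw.\]
Summing over $x$ gives $\sum_xu(x)Z(x)\leq C\Omega F(u)$.
Finally, $Ne^{-L}\Omega\leq C\theta^{\gamma-3(d-1)/2}=C\theta^3$.
\qed

\noindent{\bf Proof of Theorem 1.}

We begin with integrability. The function $\E u_t$ is a sub-solution of
$u_t=\mu*u+(r-1)u$, and $h\leq C_Ne^\zeta$.
We also have $\sum_y\mu(y)e^{p\cdot y+\ell(y)}\leq C$ and
$\sum_{x_1\leq0}e^{\zeta(x-a)}\leq C_Ne^{-p\cdot a}$.
Hence $\E\Psi_t(a)\leq C_Ne^{Ct}e^{-p\cdot a}$, where the index $t$ means
that $u=u_t$. Since $\chi(a)\min\{1,e^{-p\cdot a}\}$ is integrable,
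$\E F(u_t)$ is locally bounded.
Moreover, $|\mathcal Kh|+|\nabla h|+h^2\leq C_Nh$.
These bounds justify It\^o's formula, Fubini's theorem and the integration
by parts below.

By It\^o's formula and $f(u)\leq ru$, the drift of $1-\Phi_t(a)$ is at most
\[\Phi_t(a)\Bigl(N\sum_xu_t(x)\mathcal Kh(x-a)
-\frac N2\sum_xh(x-a)^2u_t(x)(1-u_t(x))\Bigr).\]
We use $N\sum_xh(x-a)^2u_t(x)^2\leq\Psi_t(a)^2/N$ and
$\mathcal Kh-h^2/2=R+v_\theta\cdot\nabla h$. The drift is then at most
\[-v_\theta\cdot\nabla_a(1-\Phi_t(a))
+N\Phi_t(a)\sum_xu_t(x)R(x-a)+\frac{\Phi_t(a)\Psi_t(a)^2}{2N}.\]
Multiply this by $\chi(a)$ and integrate over $a$.
After an integration by parts, the first term gives at most
$(p\cdot v_\theta/2+C\theta^3)F(u_t)$.
The second gives at most $C\theta^3F(u_t)$, by Lemmas 7 and 8 and
$\Phi\Psi\leq1-\Phi$.
The third gives at most $F(u_t)/N$, because $\Phi\Psi^2/2\leq1-\Phi$.
Since $p\cdot v_\theta=\lambda c_*-\omega=\lambda\hat c_N$, we conclude that
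\[\E F(u_t)\leq F(u_0)\,e^{(\lambda\hat c_N/2+C\theta^3)t}.\]

For $a\in x-\mathcal B_L$, we have $\Psi(a)\geq u(x)$.
So $\chi(x)u(x)\leq C_NF(u)$. By uniqueness of solutions, $\E u_t(x)$
depends on $x$ only through $x_1$. For a given $x_1$, we can choose the other
coordinates so that $|\Pi x|\leq C$, because $n\cdot e_1\neq0$. Therefore
\[\E u_t(x)\leq C_N\exp\Bigl(-\frac\lambda2
\bigl(x_1-(\hat c_N+C\theta^3)t\bigr)\Bigr)\]
for all $x$ and $t$, which proves the theorem.
\qed

\section{Basic facts for a random walk in a strip}

In this section and the next, $L$ is an arbitrary large number.
Let $Y_t$ be the random walk on $\Z^d$ that starts at $0$ and jumps by $y$
at rate $e^{\lambda y_1}\mu(y)$. Put
\[X_t:=X_0+p\cdot Y_t-(\lambda c_*-\omega)t,\qquad
\tau:=\inf\{t\geq0\ |\ X_t\notin I\}.\]
The generator $\A$ of $X$ satisfies Hypotheses 4; it is the operator in the
proof of Lemma 7 with $p'=0$.
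The generator of the time-reversed process also satisfies them. Put
\[q_t(z,z'):=e^{\omega t}\,\PP(\tau>t,\ X_t=z'\ |\ X_0=z).\]
For fixed $t$ and $z$, this kernel is supported on a translate of
$\lambda\Z$, and sums over $z'$ run over that set.
With $z_0:=L-b_2$, we write
\[Q_t\phi:=\sum_{z'}q_t(z_0,z')\phi(z').\]
Finally, let $g(t):=L^{1/4}$ for $t<L^2$, and $g(t):=1$ for $t\geq L^2$.

\begin{lemma} \
For $z,z'\in I$ and $t\geq0$, we have
\[\sum_{z'}q_t(z,z')W(z')+\kappa\int_0^t\sum_{z'}q_s(z,z')\rho(z')\,ds
\leq W(z),\tag{4.1}\]
\[q_t(z,z')\leq CL^{-3}W(z)W(z')\quad\text{if }t\geq L^2,\tag{4.2}\]
\[q_t(z,z')\leq Cg(t)L^{-3}e^{\delta(L-z+z')/2}.\tag{4.3}\]
Moreover,
\[\int_0^\infty Q_t\rho_+\,dt+\sum_{i=0}^\infty Q_i\rho_+\leq C.\tag{4.4}\]
\end{lemma}

\pf
Dynkin's formula up to the time $t\wedge\tau$ and Lemma 5 give (4.1).
Applied to $\tilde W$, they give $\E(\tau\,|\,X_0=z)\leq CLW(z)$.
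So $\PP(\tau>t\,|\,X_0=z)\leq CLW(z)/t$, and the same is true for the
reversed process.

The number of jumps of $Y$ equal to $e_1$ is a Poisson variable independent
of the other jumps. Hence $\PP(X_t=z')\leq Ct^{-1/2}$.
Divide $[0,t]$ into three equal parts. Use the survival estimate on the first,
this local estimate on the second, and the reversed survival estimate on the
third. The result is
\[q_t(z,z')\leq CL^2t^{-5/2}W(z)W(z')\qquad(0<t\leq L^2).\tag{4.5}\]
For $t\geq L^2$, we compose $q_{t-L^2}$ with $q_{L^2}$ and apply (4.1)
and (4.5). This proves (4.2).

We have $W(z)W(z')\leq Ce^{\delta(L-z+z')/2}$.
So (4.3) follows from (4.2) and (4.5) when $t\geq L^{1.9}$.
Let $t<L^{1.9}$. If $|z-z'|<L/4$, the right side of (4.3) is exponentially
large in $L$, while $q_t(z,z')\leq W(z)\leq L$.
If $|z-z'|\geq L/4$, take $\eta:=L^{-0.95}$. Then
\[\E e^{\pm\eta(X_t-X_0)}\leq e^{Ct(\eta^2+\eta\theta^2)}\leq C,\]
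and hence $q_t(z,z')\leq Ce^{-L^{0.05}/4}$. Thus (4.3) holds in all cases.

The integral in (4.4) is bounded by (4.1), since $W(z_0)\leq C$.
For $s\in[i-1,i]$, we have $Q_i\rho_+\leq CQ_s\rho_+$, because
$\E e^{\delta(X_i-X_s)}\leq C$. So the sum is bounded too.
\qed

\begin{lemma} \
There is a constant $b_1>b$ such that
\[\int_JQ_t\one_{[L-b_1,L]}\,dt\geq C^{-1}L^{-3}|J|\]
for every interval $J\subset[L^2,3L^3]$ of length $|J|\geq L^{5/2}$.
\end{lemma}

\pf
By Lemma 6 and Dynkin's formula,
$Q_t\varphi\geq Q_tU\geq e^{-C\theta^3t}\geq C^{-1}$ for $t\leq3L^3$.
By (4.2), we have $q_t(z_0,z')\leq CL^{-3}W(z')$ for $t\geq L^2$.
So $Q_t1\leq C/L$ and $Q_t\varphi\leq C$ for such $t$.
Let $t_1<t_2$ be the ends of $J$. Since $\varphi$ vanishes outside $I$,
\begin{align*}
C\geq Q_{t_2}\varphi-Q_{t_1}\varphi&=\int_JQ_t(\A+\omega)\varphi\,dt\\
&\geq C^{-1}L^{-2}|J|-CL^{-3}|J|-CL\int_JQ_t\rho_+\,dt.
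\end{align*}
As $|J|\geq L^{5/2}$, this gives $\int_JQ_t\rho_+\,dt\geq C^{-1}L^{-3}|J|$.
By (4.2), the points $z'<L-b_1$ contribute at most
$Ce^{-\delta b_1/2}L^{-3}|J|$ to this integral.
We take $b_1$ large and use $\rho_+\leq1$ on $I$.
\qed

\section{A result on branching random walks with competition}

Start with one particle at $0\in\Z^d$. Each particle jumps by $y$ at rate
$\mu(y)$ and splits into two at rate $r$.
The {\it height} of a particle at the site $x$ at time $t$ is
\[z_0+p\cdot x-(\lambda c_*-\omega)t.\]
A particle is removed when its height leaves $I$.
We call this the {\it free system}.

Let $\varepsilon>0$. For each ordered pair $(v,v')$ of particles at the same
site, including $v=v'$, let $v'$ {\it attack} $v$ at rate $\varepsilon$.
The initial particle is {\it living}. When a living particle attacks $v$,
the particle $v$ and its future descendants cease to be living.
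Thus $m$ living particles at one site suffer deaths at the total rate
$\varepsilon m^2$. A particle is certainly living if its line of descent
has never been attacked.

\begin{proposition} \
There is a constant $C_3$ with the following property.
Let $J\subset[L^2,3L^3]$ be an interval with $|J|\geq L^{5/2}$, and put
\[\alpha:=L^{-3}|J|,\qquad\Gamma:=\varepsilon e^LL^{-\gamma}.\]
Suppose $\Gamma^{4\delta}\leq\alpha/C_3$.
Then, with probability at least $\alpha^2/C_3$, there is a living particle
of height at least $L-b_1$ at some time in $J$.
\end{proposition}

\pf
We use the many-to-one formula in its spine form, see [13].
The expectation of a sum over the particles present at time $t$ equals the
expectation of the term of one marked particle, with the weight
\[e^{\omega t}e^{z_0-X_t}\one_{\{\tau>t\}}\qquad(X_0=z_0).\]
The marked particle moves as $Y$. At rate $2r$ it emits particles, which
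start independent free systems.

Let $\mathcal N$ be the integral over $t\in J$ of the number of particles of
the free system with height at least $L-b_1$.
Let $\mathcal N'\leq\mathcal N$ be the same integral for living particles.
We shall apply the second moment method to $\mathcal N'$.

\vspace*{0.4em}

{\it Step 1: the free system.} \
By Lemma 10, $\E\mathcal N\geq\alpha/C$.
Let $G(t,z)$ be the expected future contribution to $\mathcal N$ of a particle
of height $z$ at time $t$ and its descendants.
By (4.1), $G(t,z)\leq Ce^{z-L}W(z)$.
Splitting pairs of contributions at their last common ancestor, we have
\[\E\mathcal N^2=2\int_0^\infty\E\sum_v
\Bigl(\one_{\{t\in J,\,z_v\geq L-b_1\}}G(t,z_v)+rG(t,z_v)^2\Bigr)dt,\]
where $z_v$ is the height of $v$ at time $t$.
Each term is at most $Ce^{2(z_v-L)}W(z_v)^2$, and
$e^{z-L}W(z)^2\leq C\rho_+(z)$ on $I$. So (4.4) gives
\[\E\mathcal N^2\leq C\int_0^\infty Q_t\rho_+\,dt\leq C.\tag{5.1}\]

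{\it Step 2: the probability of an attack.} \
Consider a particle of height $z$. Let $m$ be the expected number of its free
descendants, after a time $t$, at a given site of height $z'$.
The numbers of jumps of $Y$ equal to $e_2,\dots,e_d$ are Poisson variables.
They are independent of each other and of the remaining jumps, and they do not
affect $X$. Hence, by (4.3),
\begin{align*}
m&\leq C(1+t)^{-(d-1)/2}e^{z-z'}q_t(z,z')\\
&\leq Ce^LL^{-3}g(t)(1+t)^{-(d-1)/2}e^{-(L-z+z')/2}.
\end{align*}
Given the path of the marked particle, with $\tau>t$, the expected number of
attacks on it up to time $t$ is therefore at most
\[\varepsilon t+C\varepsilon e^LL^{-3}\iint_{0<s<s'<t}
\frac{g(s'-s)}{(1+s'-s)^{(d-1)/2}}\,e^{-(L-X_s+X_{s'})/2}\,ds\,ds'.\]
This expectation is too large when $d\geq3$, because of rare paths that cross
$I$ quickly. We therefore truncate it.
Put $\beta:=4\delta\leq1/(3d)$. Divide the domain of integration along unit
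squares, and use $\min\{1,\sum a_k\}\leq\sum a_k^\beta$ for $a_k\geq0$.
The conditional probability of an attack is then at most
\[\varepsilon t+C(\varepsilon e^LL^{-3})^\beta\sum_{0\leq i\leq j\leq t}
\frac{g(j-i-1)^\beta}{(1+j-i)^{\beta(d-1)/2}}\,V_{ij},\tag{5.2}\]
where $i,j$ are integers and
\[V_{ij}:=e^{-2\delta(L-X_i)}e^{-2\delta X_j}e^{2\delta(O_i+O_j)},\qquad
O_i:=\sup_{i\leq s\leq i+1}|X_s-X_i|.\]
Each $O_i$ is independent of the path up to time $i$, and
$\E e^{5\delta O_i}\leq C$ by Hypothesis 4 (i).

\vspace*{0.4em}

{\it Step 3: the expected loss.} \
Put
\[T_{ij}:=\E\Bigl[V_{ij}\int_j^\infty e^{\omega t}
\one_{\{\tau>t,\,X_t\geq L-b_1\}}\,dt\Bigr].\]
We claim that
\[T_{ij}\leq Cg(j-i-1)L^{-3}Q_i\rho_+\qquad(i\leq j).\tag{5.3}\]
Given the path up to time $j+1$, the expectation of the integral is at most
$Ce^{\omega j}\one_{\{\tau>j\}}W(X_j)(1+O_j)$, by (4.1) and $|W'|\leq2$.
For $i=j$, this gives $T_{ii}\leq Ce^{-2\delta L}Q_iW$.
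That implies (5.3), since $W\leq L$ and $\rho_+\geq e^{-\delta L}$ on $I$.
For $i<j$, we integrate out $O_j$ and use
$W(z)e^{-2\delta z}\leq Ce^{-\delta z}$ on $I$ to get
\[T_{ij}\leq C\,\E\bigl[e^{\omega j}\one_{\{\tau>j\}}
e^{-2\delta(L-X_i)+2\delta O_i}\,e^{-\delta X_j}\bigr].\]
Now condition on the path up to time $i+1$. On $\{\tau>i+1\}$, (4.3) gives
\[\sum_{z'}q_{j-i-1}(X_{i+1},z')e^{-\delta z'}
\leq Cg(j-i-1)L^{-3}e^{\delta(L-X_i+O_i)/2}.\]
Integrating out $O_i$ proves (5.3).

We may assume $C_3\geq3$, so that $\Gamma\leq1$.
Then $\varepsilon L^3\leq\Gamma\leq\Gamma^\beta$ for large $L$.
We combine the many-to-one formula with (5.2), (5.3) and (4.4).
Since $\E\mathcal N\leq C$ by (5.1), we obtain
\[\E(\mathcal N-\mathcal N')\leq C\Gamma^\beta
+C(\varepsilon e^LL^{-3})^\beta L^{-3}\sum_{0\leq k\leq3L^3}
\frac{g(k-1)^{1+\beta}}{(1+k)^{\beta(d-1)/2}}.\]
The terms with $k\leq L^2+1$ add up to at most $CL^{5/2}$, and the others to
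at most $CL^{3-3\beta(d-1)/2}$.
The second bound dominates, because $3\beta(d-1)/2\leq1/2$.
As $3+3(d-1)/2=\gamma$, it follows that
\[\E(\mathcal N-\mathcal N')\leq C\Gamma^\beta.\]
For large $C_3$, this gives $\E\mathcal N'\geq\alpha/C$. By (5.1),
\[\PP(\mathcal N'>0)\geq(\E\mathcal N')^2/\E\mathcal N^2\geq\alpha^2/C,\]
and the proposition follows.
\qed

\section{Proof of Theorem 2}

By the comparison theorem for (1.2), we may assume $f(u)=ru(1-u)$.
Let $\xi_t$ be the particle system on $\Z^d$ that starts from one particle
at $0$ and evolves as follows. Each particle jumps by $y$ at rate $\mu(y)$ and
splits into two at rate $r$. Each unordered pair at the same site merges into
one particle at rate $1/N$.
The duality relation of [22], after a reflection, is
\[\E(1-u_t(x))=\E\prod_{y}(1-u_0(x-y))^{\xi_t(y)}.\]
Let $M_t$ be the largest first coordinate of a particle of $\xi_t$.
For our initial datum, the relation becomes
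\[\E u_t(x)=\PP(M_t\geq x_1).\tag{6.1}\]
The system $\xi$ never dies out, and a line of descent in it, chosen at random
at each splitting, is a random walk with jump rates $\mu$.
The next lemma replaces $\xi$ by independent pieces.

\begin{lemma} \
Suppose $\xi$ contains $k$ given particles at some time.
From these particles, start $k$ independent translated copies of the system of
Section 5 with $\varepsilon=k/(2N)$.
There is a coupling in which, at every site and every later time, their total
number of living particles does not exceed the number of particles of $\xi$.
\end{lemma}

\pf
Match each living particle with a distinct particle of $\xi$ at the same site,
and let matched particles jump and split together.
Removal on leaving a strip preserves the order.
A merger in $\xi$ can destroy the order only at a site where the two numbers
are equal, say $m=m_1+\dots+m_k$. At such a site, living particles die at the
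rate
\[\varepsilon\sum_im_i^2\geq\frac{\varepsilon m^2}k\geq\frac{m(m-1)}{2N},\]
and the right side is the rate of mergers. So each such merger can be coupled
with a death. We renew the matching after each event.
\qed

Put $T:=L_N^3$ and $j_1:=\lceil2\log T\rceil$, and consider the consecutive
intervals
\[J_j:=\bigl[(2-1/j)T,\ (2-1/(j+1))T\bigr)\qquad(j\geq1).\]

\begin{lemma} \
There are constants $j_0$ and $C_4$ such that, for all large $N$ and all
integers $j\in[j_0,j_1]$,
\[\PP\bigl(M_t\geq\hat c_Nt-C_4j\text{ for some }t\in J_j\bigr)\geq1-e^{-j}.\]
\end{lemma}

\pf
Put $k:=j^6$ and $s:=3j/r$. Follow the first $k$ particles to appear in $\xi$,
and ignore later offspring. In the absence of mergers, the probability that
fewer than $k$ have appeared by time $s$ is at most $ke^{-rs}=ke^{-3j}$.
Since $\Lambda$ is finite near $0$, there is a constant $a$ such that a random
walk with jump rates $\mu$ has first coordinate below $-aj$ at time $s$ with
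probability at most $e^{-3j}$.
The probability of a merger among the followed particles before time $s$ is at
most $k^2s/N$. So, outside an event of probability
\[2ke^{-3j}+k^2s/N\leq e^{-j}/2,\]
the configuration $\xi_s$ contains $k$ particles with first coordinate at least
$-aj$. Here $j_0$ and $N$ are large, and we used $e^j\leq eT^2$.

Apply Lemma 12 to these particles with $L:=L_N-j$, and take $J:=J_j-s$ in
Proposition 11. For large $N$, we have $J\subset[L^2,3L^3]$,
$|J|\geq L^{5/2}$ and $\alpha\geq1/(2j^2)$. Moreover,
\[\Gamma=\frac{j^6}{2N}\,N(\log N)^\gamma e^{-j}L^{-\gamma}\leq Cj^6e^{-j}.\]
So the condition $\Gamma^{4\delta}\leq\alpha/C_3$ holds if $j_0$ is large.
The probability that the event of Proposition 11 fails for all $k$ copies is
at most $(1-C^{-1}j^{-4})^{j^6}\leq e^{-j}/2$.
If it occurs for one copy, then for some $t\in J_j$,
\[\lambda M_t\geq-\lambda aj+(\lambda c_*-\omega)(t-s)-b_1.\]
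Here $\omega=\sigma_0^2\pi^2/(2(L_N-j)^2)$, so
$\lambda c_*-\omega\geq\lambda\hat c_N-Cj/T$.
Since $t\leq2T$, we get $M_t\geq\hat c_Nt-C_4j$.
\qed

\noindent{\bf Proof of Theorem 2.}

Let $T_1$ be the first time $t$ such that, for some $j\in[j_0,j_1]$,
\[t\in J_j\quad\text{and}\quad M_t\geq\hat c_Nt-C_4j.\]
If there is no such time, put $T_1:=2T$.
Then $T_1$ is a stopping time with values in $[T,2T]$.
Put $\Delta_1:=\max\{\hat c_NT_1-M_{T_1},0\}$.

On $\{T_1\in J_j\}$ with $j\leq j_1$, we have $\Delta_1\leq C_4j$ by right
continuity. For $j>j_0$, this event has probability at most $e^{-(j-1)}$,
by Lemma 13. Also, $\PP(T_1=2T)\leq e^{-j_1}\leq T^{-2}$.
On this last event, we bound $M_{2T}$ from below by the first coordinate of one
line of descent, whose $L^2$ norm is at most $CT$.
The Cauchy-Schwarz inequality then gives
\[\E\Delta_1\leq C_4j_0+C_4\sum_{j>j_0}je^{-(j-1)}+CT\cdot T^{-1}\leq C.\]

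At the time $T_1$, keep one particle that attains $M_{T_1}$, discard the others,
and repeat the construction from that particle.
Discarding particles only decreases $\xi$.
By the strong Markov property, we obtain independent copies $(T_i,\Delta_i)$
of $(T_1,\Delta_1)$ with
\[M_{T_1+\dots+T_m}\geq\hat c_N(T_1+\dots+T_m)-(\Delta_1+\dots+\Delta_m).\]
Between two consecutive restarting times, we bound $M_t$ from below by a line
of descent of the kept particle. Its maximal displacements during these
intervals are identically distributed and integrable, so they are $o(m)$
almost surely. Since $T_i\geq T$, the law of large numbers yields
\[\liminf_{t\to\infty}\frac{M_t}t\geq\hat c_N-\frac CT
\quad\text{almost surely}.\]
By (6.1), we conclude that $c_N^-\geq\hat c_N-CL_N^{-3}$.
\qed

\noindent{\bf Proof of Corollary 3.}

Combine Theorems 1 and 2 with $c_N^-\leq c_N^+$, and expand $L_N^{-2}$.
\qed

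\newpage

\[ \begin{array}{c} \mbox{R\scriptsize EFERENCES} \end{array} \]

[1] M. Alfaro and J. Coville, Propagation phenomena in monostable
integro-differential equations: acceleration or not?,
{\it J. Differential Equations}, 263 (2017), 5727-5758.

[2] J. B\'erard and J.-B. Gou\'er\'e, Brunet-Derrida behavior of
branching-selection particle systems on the line,
{\it Comm. Math. Phys.}, 298 (2010), 323-342.

[3] J. Berestycki, N. Berestycki and J. Schweinsberg, The genealogy of
branching Brownian motion with absorption,
{\it Ann. Probab.}, 41 (2013), 527-618.

[4] E. Bouin, J. Coville and X. Zhang, Acceleration or finite speed propagation
in integro-differential equations with logarithmic Allee effect,
arXiv:2412.06505.

[5] \'E. Brunet and B. Derrida, Shift in the velocity of a front due to a
cutoff, {\it Phys. Rev. E}, 56 (1997), 2597-2604.

[6] \'E. Brunet, B. Derrida, A. H. Mueller and S. Munier, Phenomenological
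theory giving the full statistics of the position of fluctuating pulled fronts,
{\it Phys. Rev. E}, 73 (2006), 056126.

[7] J. G. Conlon and C. R. Doering, On travelling waves for the stochastic
Fisher-Kolmogorov-Petrovsky-Piscunov equation,
{\it J. Stat. Phys.}, 120 (2005), 421-477.

[8] J. Coville, J. D\'avila and S. Mart\'inez, Nonlocal anisotropic dispersal
with monostable nonlinearity,
{\it J. Differential Equations}, 244 (2008), 3080-3118.

[9] R. A. Fisher, The wave of advance of advantageous genes,
{\it Ann. Eugenics}, 7 (1937), 355-369.

[10] J. Garnier, Accelerating solutions in integro-differential equations,
{\it SIAM J. Math. Anal.}, 43 (2011), 1955-1974.

[11] C. Graham, The Bramson correction for integro-differential Fisher-KPP
equations, {\it Commun. Math. Sci.}, 20 (2022), 563-596.

[12] O. Hallatschek and D. S. Fisher, Acceleration of evolutionary spread by
long-range dispersal, {\it Proc. Natl. Acad. Sci. USA}, 111 (2014),
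E4911-E4919.

[13] S. C. Harris and M. I. Roberts, The many-to-few lemma and multiple spines,
{\it Ann. Inst. H. Poincar\'e Probab. Statist.}, 53 (2017), 226-242.

[14] H. Kesten, Branching Brownian motion with absorption,
{\it Stochastic Process. Appl.}, 7 (1978), 9-47.

[15] M. Kimura and G. H. Weiss, The stepping stone model of population
structure and the decrease of genetic correlation with distance,
{\it Genetics}, 49 (1964), 561-576.

[16] A. N. Kolmogorov, I. G. Petrovsky and N. S. Piskunov, \'Etude de
l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et
son application \`a un probl\`eme biologique,
{\it Bull. Univ. Moskov. Ser. Internat. A}, 1 (1937), 1-25.

[17] H. Lacoin, New bounds for the free energy of directed polymers in
dimension $1+1$ and $1+2$, {\it Comm. Math. Phys.}, 294 (2010), 471-503.

[18] P. Maillard, Speed and fluctuations of $N$-particle branching Brownian
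motion with spatial selection,
{\it Probab. Theory Related Fields}, 166 (2016), 1061-1173.

[19] C. Mueller, L. Mytnik and J. Quastel, Effect of noise on front propagation
in reaction-diffusion equations of KPP type,
{\it Invent. Math.}, 184 (2011), 405-453.

[20] K. Schumacher, Travelling-front solutions for integro-differential
equations. I, {\it J. Reine Angew. Math.}, 316 (1980), 54-70.

[21] T. Shiga and A. Shimizu, Infinite dimensional stochastic differential
equations and their applications,
{\it J. Math. Kyoto Univ.}, 20 (1980), 395-416.

[22] T. Shiga and K. Uchiyama, Stationary states and their stability of the
stepping stone model involving mutation and selection,
{\it Probab. Theory Related Fields}, 73 (1986), 87-117.

[23] H. F. Weinberger, Long-time behavior of a class of biological models,
{\it SIAM J. Math. Anal.}, 13 (1982), 353-396.

[24] H. Yagisita, Existence and nonexistence of traveling waves for a nonlocal
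monostable equation, {\it Publ. Res. Inst. Math. Sci.}, 45 (2009), 925-953
(arXiv:0810.3317).

\end{document}
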